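\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\ptl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{The optimal $C^{\alpha}$ regularity of H\"ormander equations with drift and measurable coefficients}
\author{Claude}
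\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weak solutions of $X_0u+\sum X_i^*(a_{ij}X_ju)=f$, with measurable uniformly elliptic $a_{ij}$ and bounded $f$, are shown to be H\"older continuous for every system of smooth vector fields $X_0,\dots,X_m$ satisfying H\"ormander's condition. That condition is also necessary. The exponent is $\exp(-C\sqrt{\Lambda/\lambda})$, where $\Lambda/\lambda$ is the ellipticity ratio and $C$ depends only on $m$ and the step. This dependence on $\Lambda/\lambda$ is optimal already for the Kolmogorov equation in three variables. We also prove the Harnack inequality on the whole interior of the propagation set, with a constant of optimal order.
\end{abstract}

{\small keywords: H\"ormander's condition, ultraparabolic equations, measurable coefficients, $C^{\alpha}$ regularity, Harnack inequality}

\section{Introduction}

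An ultraparabolic equation diffuses in some directions only, and relies on its drift to regularize in the others. The simplest example is
\begin{equation}\label{kol}
\ptl_tu=v\,\ptl_xu+\ptl_v\big(a(t,x,v)\,\ptl_vu\big).
\end{equation}
For smooth coefficients, H\"ormander's theorem \cite{Ho} gives regularity under a condition on commutators. For measurable coefficients one expects a theorem of De Giorgi--Nash--Moser type. We show that such a theorem holds under H\"ormander's condition alone, and we find how its exponent depends on the ellipticity.

Most earlier work concerns the equations with linear drift
\begin{equation}\label{lin}
\sum_{i,j=1}^{m}\ptl_{x_i}(a_{ij}\ptl_{x_j}u)+\langle x,BDu\rangle-\ptl_tu=0,
\end{equation}
where $B$ is a constant matrix for which H\"ormander's condition holds. Local boundedness is due to Pascucci and Polidoro \cite{PP} and to Cinti, Pascucci and Polidoro \cite{CPP}. H\"older continuity was proved by Zhang \cite{Z} in the dilation invariant case and by Wang and Zhang \cite{WZ} for general $B$; lower order terms were added in \cite{WZ3}. Golse, Imbert, Mouhot and Vasseur \cite{GIMV} proved the Harnack inequality in the kinetic case. Quantitative proofs and extensions are in \cite{GI,GM,AR,ADG}, and a version on attainable sets is in \cite{AEP}. Dietert, Mouhot, Niebel and Zacher \cite{DMNZ} obtained the optimal Harnack constant and the optimal range in the weak Harnack inequality for kinetic equations, also of higher order, by means of explicit trajectories.

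Less is known for other vector fields. The case where $X_0=\ptl_t$ and the diffusion fields generate all space directions by themselves is classical, see for instance \cite{Re}. Zhu \cite{Zhu} treated kinetic equations with more general transport operators. Equations on homogeneous groups were studied by Wang and Zhang \cite{WZ2}, and by Citti, Manfredini and Sire \cite{CMS}, whose Harnack constant depends on the solution. The work closest to ours is that of Dietert and Hirsch \cite{DH}. For general vector fields with a time variable they prove local boundedness and a spreading of positivity at a fixed scale, under hypotheses on the smooth operator and on cut-off functions. They point to the Rothschild--Stein approximation as a route to H\"older continuity in general, and leave this to a later paper, which to our knowledge has not appeared.

Let $X_0,X_1,\dots,X_m$ be smooth real vector fields on an open set $\Omega\subset\R^n$. We write $Xu=(X_1u,\dots,X_mu)$, $X_j^*=-X_j-\dv X_j$ and $X^*F=\sum_{i=1}^mX_i^*F_i$. Our equation is
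\begin{equation}\label{eq}
X_0u+X^*(AXu+bu+g)=c\cdot Xu+du+f .
\end{equation}
We give $X_0$ the weight $2$ and $X_1,\dots,X_m$ the weight $1$. The weight of an iterated commutator is the sum of the weights of its entries, and the $X_j$ themselves count as commutators. The hypotheses are as follows.

\medskip
$(H_1)$ $A$ is a measurable $m\times m$ matrix, not necessarily symmetric, and for some $0<\lambda\le\Lambda$
$$A\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A\xi|^2\le\Lambda\,A\xi\cdot\xi\qquad(\xi\in\R^m).$$

$(H_2)$ There are integers $s,Q\ge2$ such that at each point of $\Omega$ some $n$ commutators are linearly independent, have weights at most $s$, and have total weight at most $Q$.

\smallskip
$(H_3)$ $b,c,g\in L^q(\Omega)$ and $d,f\in L^{q/2}(\Omega)$, where $Q<q\le\infty$.
\medskip

For symmetric $A$, $(H_1)$ means $\lambda I\le A\le\Lambda I$. On relatively compact subsets, $(H_2)$ is just H\"ormander's condition, and it serves to name $s$ and $Q$. No time variable, group law or dilation is assumed. Equation \eqref{lin} is the case $X_i=\ptl_{x_i}$, $X_0=\ptl_t-\langle x,BD\rangle$, and then $Q$ is the homogeneous dimension of space-time.

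A {\it weak solution} is a function $u\in L^{2q/(q-2)}_{\rm loc}$ with $Xu\in L^2_{\rm loc}$ that satisfies \eqref{eq} in the sense of distributions. For $q=\infty$ we thus ask only that $u,Xu\in L^2_{\rm loc}$. A {\it weak supersolution} has $\ge$ in \eqref{eq}. We put $k_0=\|g\|_q+\|f\|_{q/2}$.

\begin{thm}\label{T1}
Assume $(H_1)$--$(H_3)$. Every weak solution of \eqref{eq} belongs to $C^\alpha_{\rm loc}(\Omega)$ with
$$\alpha=\exp\big(-C\sqrt{\Lambda/\lambda}\,\big),$$
where $C$ depends only on $m$, $s$ and $Q/q$. For $\Omega'\Subset\Omega''\Subset\Omega$ we have
$\|u\|_{C^\alpha(\Omega')}\le C'(\|u\|_{L^2(\Omega'')}+k_0)$,
where $C'$ depends only on the vector fields, the sets, $\lambda,\Lambda,q$ and the norms of $b,c,d$.
\end{thm}

An {\it admissible path} is a path in $\Omega$ made of finitely many forward integral curves of $X_0,\pm X_1,\dots,\pm X_m$. The {\it propagation set} $\cP(y)$ is the closure in $\Omega$ of the set of starting points of admissible paths ending at $y$.

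\begin{thm}\label{T2}
Assume $(H_1)$--$(H_3)$. Let $\cK$ be a compact subset of the interior of $\cP(y)$, and let $0<p<Q/(Q-2)$. There are a neighbourhood $U$ of $y$ and a constant $C$ such that
\begin{equation}\label{wh}
\|u\|_{L^p(\cK)}\le e^{C(\Lambda+1/\lambda)}\big(\inf_Uu+k_0\big)
\end{equation}
for all weak supersolutions $u\ge0$, and
$$\sup_{\cK}u\le e^{C(\Lambda+1/\lambda)}\big(\inf_Uu+k_0\big)$$
for all weak solutions $u\ge0$. Here $U$ and $C$ depend only on the vector fields, $\Omega,\cK,y,p,q$ and the norms of $b,c,d$.
\end{thm}

A scale invariant version is given in Lemma \ref{inv}. The next result shows that Theorem \ref{T1} is sharp in both its conclusion and its hypothesis.

\begin{thm}\label{T3}
{\rm(a)} There is $c_0>0$ such that for every large $K$ there are a measurable function $a$ with $1/K\le a\le K$ and a bounded weak solution of \eqref{kol} in $(0,\infty)\times\R^2$ which is not in $C^\alpha_{\rm loc}$ for $\alpha=e^{-c_0K}$.

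{\rm(b)} If H\"ormander's condition fails at $x_0$, then for some bounded $f$ the equation $X_0u+X^*Xu=f$ has a bounded weak solution which is not H\"older continuous near $x_0$.
\end{thm}

By adding variables on which $u$ does not depend, (a) applies to every $m\ge1$. For uniformly elliptic equations the exponent $e^{-CK}$ is due to Bombieri and Giusti \cite{BG}. Guerra \cite{Gu} recently showed that it is optimal in dimension at least three, whereas in the plane the exponent is $1/K$. By (a), in the presence of a drift one diffusive direction is enough for exponential smallness. We borrow from \cite{Gu} the idea of using two wells; the construction is different.

\begin{rmk}\rm
Theorem \ref{T2} is also sharp. The solutions $e^{-\Lambda t}\cos x$ and $e^{(x+t)/\lambda}$ of the heat equations with diffusivities $\Lambda$ and $\lambda$ show that the order of the constant is right, as in Moser \cite{Mo}. The truncations of the heat kernel show that $p=Q/(Q-2)$ must be excluded. Finally, the indicator function of $\Omega\setminus\cP(y)$ satisfies $Xu=0$ and $X_0u\ge0$, and by Lemma \ref{path} its infimum near $y$ is $0$. So \eqref{wh} fails whenever $\cK\setminus\cP(y)$ has positive measure.
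\end{rmk}

As in \cite{WZ}, the proof applies a Poincar\'e type inequality to a function of $\log u$. We use no fundamental solution. Its place is taken by an $L^1$ estimate in which $X_0V+X^*G$ need only be a measure (Lemma \ref{sob}), so that one-sided inequalities of either sign are allowed. The sharp constants come from the fact that $(\Lambda+1/\lambda)^{-1}\log u$ satisfies inequalities in which the ellipticity no longer appears. All estimates survive small perturbations of the vector fields, and the lifting of Rothschild and Stein \cite{RS} then carries them to all small scales.

\section{Some Preliminary Results}

In Sections 2 and 3 we assume $(H_2)$. Suprema and infima are essential ones, $\cK$ is a compact subset of $\Omega$, and $\|\nu\|$ is the total variation of a measure $\nu$. We call a constant {\it stable} if it can be kept when $X_0,\dots,X_m$ are changed by a sufficiently small amount in $C^\ell$, for some finite $\ell$. The constants of this section depend on the vector fields only through finitely many derivatives and a lower bound for the determinants in $(H_2)$, on a compact set. They are therefore stable.

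Let $F_\delta$ be the usual mollification of $F$. For a smooth vector field $T$, an integration by parts gives
\begin{equation}\label{fr}
T(F_\delta)(x)-(TF)_\delta(x)=\int_{|y|\le\delta}\big(F(x-y)-F(x)\big)k_\delta(x,y)\,dy,\qquad|k_\delta|\le C\delta^{-n}.
\end{equation}
Hence the left side tends to $0$ in $L^p_{\rm loc}$ if $F\in L^p_{\rm loc}$, $1\le p<\infty$, and the same is true with $T^*$ for $T$. This is Friedrichs' lemma.

\begin{lemma}\label{chain}
Let $u,Xu,F\in L^2_{\rm loc}$, $H\in L^1_{\rm loc}$ and $\pm(X_0u+X^*F-H)\ge0$. Let $\beta$ be $C^2$ and nondecreasing on a closed interval containing the range of $u$, with $\beta''$ bounded. If $\beta'$ is bounded, or if $uH\in L^1_{\rm loc}$, then $X\beta(u)=\beta'(u)Xu$ and
$$\pm\big(X_0\beta(u)+X^*(\beta'(u)F)-\beta'(u)H+\beta''(u)F\cdot Xu\big)\ge0 .$$
\end{lemma}
\pf By Friedrichs' lemma, $Xu_\delta\to Xu$ in $L^2_{\rm loc}$ and $\pm(X_0u_\delta+X^*F_\delta-H_\delta)\ge e_\delta$ with $e_\delta\to0$ in $L^2_{\rm loc}$. If $\beta'$ is bounded, multiply by $\beta'(u_\delta)$ and let $\delta\to0$. Otherwise replace $\beta'$ by $L\tanh(\beta'/L)$ and let $L\to\infty$, using $|\beta'(u)|\le C(1+|u|)$ and dominated convergence. \eop

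We write $x\prec y$ if there is an admissible path $y=e^{t_kT_k}\cdots e^{t_1T_1}x$, with $T_i\in\{X_0,\pm X_1,\dots,\pm X_m\}$ and $t_i>0$, such that the end point has rank $n$ as a function of $(t_1,\dots,t_k)$ at these times. The next lemma is Krener's argument \cite{Kr}.

\begin{lemma}\label{path}
The interior of $\cP(y)$ meets every neighbourhood of $y$, and each of its points $x$ satisfies $x\prec y$.
\end{lemma}
\pf Let $U$ be an open neighbourhood of a point $x$. Among the admissible paths from $x$ inside $U$, take one of maximal rank. The rank is constant for nearby times, so the corresponding end points form a submanifold. Every $X_j$ is tangent to it, since otherwise one more short arc would increase the rank. So are all commutators, and the rank is $n$. Thus $\{z\in U:x\prec z\}$ contains a nonempty open set. If $U\subset\cP(y)$, some $z$ in this open set is the start of an admissible path to $y$, and $x\prec y$ follows. The same argument at $y$, with $-X_0$ for $X_0$, proves the first assertion. \eop

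Let $\g$ be the free Lie algebra on generators $e_0,e_1,\dots,e_m$ of weights $2,1,\dots,1$, modulo the brackets of weight greater than $s$. Complete the generators to a basis $e_0,\dots,e_N$ of iterated brackets, with weights $\omega_0,\dots,\omega_N$. Let $\B$ be the Euclidean unit ball in this basis, and let $\delta_re_k=r^{\omega_k}e_k$. The left invariant vector fields of the associated group, in exponential coordinates, are
$$Y_k(\xi)=J(\xi)^{-1}e_k,\qquad J(\xi)=\sum_{i<s}\frac{(-\ad\xi)^i}{(i+1)!}.$$
They are divergence free and depend only on $m$ and $s$.

For $k>m$ let $X_k$ be the commutator of $X_0,\dots,X_m$ corresponding to $e_k$, and define the linear map $\pi$ by $\pi e_k=X_k$. By freeness, $\pi[\xi,\zeta]=[\pi\xi,\pi\zeta]$ when $\xi,\zeta$ are homogeneous of total weight at most $s$. In particular the commutators in $(H_2)$ may be taken among $X_0,\dots,X_N$. Put
$$\Phi_{x,r}(\xi)=e^{\pi\delta_r\xi}x,\qquad \cB_r(x)=\Phi_{x,r}(\B).$$
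We need the lifting theorem of \cite{RS} in the following form; compare Goodman \cite{Go}.

\begin{lemma}\label{lift}
There is $r_0\in(0,1)$ such that, for $x\in\cK$ and $r\le r_0$, the map $\Phi=\Phi_{x,r}$ is a submersion on $\B$, and there are smooth vector fields $Z_0,\dots,Z_N$ on $\B$ with
$$d\Phi(Z_k)=r^{\omega_k}X_k\circ\Phi,\qquad\|Z_k-Y_k\|_{C^\ell(\B)}\le C_\ell\,r\quad\text{for all }\ell .$$
\end{lemma}
\pf All $O$-terms are understood in $C^\ell(\B)$. With $S=\pi\delta_r\xi$ and $T=\pi\delta_r\zeta$, variation of constants gives
$d\Phi(\xi)\zeta=\int_0^1((e^{tS})_*T)(\Phi(\xi))\,dt$.
By Taylor's formula in $t$,
$$(e^{tS})_*T=\sum_{i<s}\frac{(-t)^i}{i!}(\ad S)^iT+O(r^{s+1}).$$
Moreover $(\ad S)^iT=\pi\delta_r(\ad\xi)^i\zeta+O(r^{s+1})$, because the terms of weight at most $s$ agree. Taking $\zeta=J(\xi)^{-1}e_k$, we get $d\Phi(Y_k)=r^{\omega_k}X_k\circ\Phi+O(r^{s+1})$. The $X_l$ span $\R^n$ and $\omega_l\le s$, so this can be written
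$$d\Phi(Y_k)=\sum_l\big(\delta_{kl}+O(r)\big)\,r^{\omega_l}X_l\circ\Phi .$$
Inverting the matrix $\delta_{kl}+O(r)$ gives the $Z_k$, and shows that $d\Phi$ is onto. \eop

For $0\le V\in L^1$ with compact support we define
$$\cE(V)=\inf_G\Big\{\int\frac{|XV|^2+|G|^2}{V}+\|X_0V+X^*G\|\Big\}\in[0,\infty],$$
with $0/0=0$. The following lemma replaces the potential estimates of \cite{PP,WZ}. Its proof uses averages along flows, an idea that goes back to \cite{Ho} and is used for kinetic equations in \cite{DMNZ}.

\begin{lemma}\label{sob}
Let $V,XV,G\in L^1$ be supported in $\cK$, and let $\nu=X_0V+X^*G$ be a finite measure. Then
\begin{equation}\label{trans}
\|V(\cdot+y)-V\|_1\le C|y|^{1/(s+1)}\big(\|V\|_1+\|XV\|_1+\|G\|_1+\|\nu\|\big).
\end{equation}
If $V\ge0$, $1\le\kappa<Q/(Q-2)$ and $0<\rho\le1$, then
\begin{equation}\label{sobolev}
\|V\|_\kappa\le C\rho^{-Q(1-1/\kappa)}\big(\|V\|_1+\rho^2\cE(V)\big).
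\end{equation}
\end{lemma}
\pf Fix $\phi\in C_0^\infty(\B)$ with integral $1$, and put
$$M_rV(x)=\int V(\Phi_{x,r}(\xi))\phi(\xi)\,d\xi,\qquad T_rV(x)=\int_{\B}V(\Phi_{x,r}(\xi))\,d\xi .$$
We use Lemma \ref{lift} on a compact neighbourhood of $\cK$, and take $r_0$ so small that these functions are supported in its interior. We first show
\begin{equation}\label{Tr}
\|T_rF\|_{\kappa}\le Cr^{-Q(1/\kappa_0-1/\kappa)}\|F\|_{\kappa_0},\qquad1\le\kappa_0\le\kappa\le\infty,
\end{equation}
for $F$ supported in $\cK$. For $\kappa_0=\kappa$ this holds because $x\mapsto\Phi_{x,r}(\xi)$ is a diffeomorphism close to the identity. For $\kappa_0=1$, $\kappa=\infty$, choose $n$ indices $I$ as in $(H_2)$ at $x$. When the other coordinates are fixed and small, $\xi_I\mapsto e^{\pi\xi}x$ is a diffeomorphism of a fixed small ball, with Jacobian bounded below. Changing variables in $\xi_I$ gives the factor $Cr^{-\sum_I\omega_k}\le Cr^{-Q}$. Interpolation proves \eqref{Tr}.

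Next, $M_rV-M_{r/2}V=\int(V\circ\Phi)\psi$, where $\psi=\phi-(\det\delta_2)\,\phi\circ\delta_2\in C_0^\infty(\B)$ has integral zero. So $\psi$ is the divergence of a vector field $\sum g_kY_k$ with $g_k\in C^\infty_0(\B)$, that is, $\psi=\sum Y_kg_k$. Each $Y_k$ is a commutator of $Y_0,\dots,Y_m$. Hence
$$\psi=\sum_{j=0}^mY_j^*a_j=\sum_{j=0}^mZ_j^*a_j+O(r),$$
with fixed $a_j\in C_0^\infty(\B)$. For smooth $V$ and $G$ this gives
$$M_rV-M_{r/2}V=\sum_{j=0}^mr^{\omega_j}\int a_j\,(X_jV)\circ\Phi+O(r)\,T_r|V| .$$
In the term $j=0$ we insert $X_0V=\nu+\sum_i(X_iG_i+G_i\dv X_i)$ and use
$$r^2\int a_0\,(X_iG_i)\circ\Phi=r\int(G_i\circ\Phi)\,Z_i^*a_0 .$$
With $\sigma=Q(1-1/\kappa)<2$ we obtain
\begin{equation}\label{dyad}
\|M_rV-M_{r/2}V\|_\kappa\le Cr\big\|T_r(|V|+|XV|+|G|)\big\|_\kappa+Cr^{2-\sigma}\|\nu\| .
\end{equation}
By mollification, Friedrichs' lemma in $L^1$ and \eqref{Tr}, this holds for all $V,G$ as in the statement.

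Let $\mathcal N$ be the bracket in \eqref{trans}. Since $M_rV\to V$ in $L^1$, summing \eqref{dyad} with $\kappa=1$ gives $\|V-M_rV\|_1\le Cr\mathcal N$. We can write $\ptl_{x_i}\Phi_{x,r}=\sum_kc_kr^{-\omega_k}d\Phi(Z_k)$ with $c_k$ bounded in $C^1(\B)$. An integration by parts in $\xi$ then gives $\|\nabla M_rV\|_1\le Cr^{-s}\|V\|_1$. The choice $r=|y|^{1/(s+1)}$ proves \eqref{trans} for small $y$, and for other $y$ it is trivial.

Now let $V\ge0$, $E=V+(|XV|^2+|G|^2)/V$ and $e=\|E\|_1+\|\nu\|<\infty$. By the Cauchy--Schwarz inequality, $T_r(V+|XV|+|G|)\le C(T_rV\cdot T_rE)^{1/2}$. So \eqref{dyad} and \eqref{Tr} give
\begin{equation}\label{dyad2}
\|M_rV-M_{r/2}V\|_\kappa\le Cr^{1-\sigma/2}\big(e\,\|T_rV\|_\kappa\big)^{1/2}+Cr^{2-\sigma}e .
\end{equation}
If $V\in L^{\kappa_0}$ and $0\le Q(1/\kappa_0-1/\kappa)<2-\sigma$, the right side is summable over dyadic $r$ by \eqref{Tr}, so $V\in L^\kappa$. Starting from $L^1$ and passing through finitely many intermediate exponents, we conclude that $V\in L^\kappa$ in all cases. We now sum \eqref{dyad2} over $r=2^{-i}r_0\rho$ and get
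$$\|V\|_\kappa\le C\rho^{-\sigma}\|V\|_1+C\big(\rho^{2-\sigma}e\,\|V\|_\kappa\big)^{1/2}+C\rho^{2-\sigma}e .$$
Young's inequality, and the infimum over $G$, give \eqref{sobolev}. \eop

The lower order terms will be measured as follows. Fix $\gamma=2Q/q\in[0,2)$. For $h\ge0$ and an open set $U$, let $[h]_U$ be the least constant such that
\begin{equation}\label{form}
\int hV\le[h]_U\,\rho^{-\gamma}\big(\|V\|_1+\rho^2\cE(V)\big)
\end{equation}
for all $0<\rho\le1$ and all $V\ge0$ with compact support in $U$ and $\cE(V)<\infty$.

\begin{cor}\label{trace}
If $U\Subset\Omega$, then $[h]_U\le C\|h\|_{q/2}$. In the setting of Lemma \ref{lift},
$$[r^2h\circ\Phi]_{\B}\le Cr^{2-\gamma}\|h\|_{q/2},$$
where the left side is formed with $Z_0,\dots,Z_m$ and the same $\gamma$.
\end{cor}
\pf The first claim follows from H\"older's inequality and \eqref{sobolev} with $\kappa=(q/2)'$. For the second, let $V\ge0$ have compact support in $\B$, and let $\bar V=\Phi_*V$ be the density of the image of $V\,d\xi$. We have $\Phi_*Z_j^*=r^{\omega_j}X_j^*\Phi_*$. Hence
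$$rX\bar V=\Phi_*\big(ZV+O(r)V\big),\qquad r^2\big(X_0\bar V+X^*(r^{-1}\Phi_*G)\big)=\Phi_*\big(Z_0V+Z^*G+O(r)V\big).$$
Also $|\Phi_*F|^2/\bar V\le\Phi_*(|F|^2/V)$, by the Cauchy--Schwarz inequality on the fibres. Therefore $r^2\cE_X(\bar V)\le C(\cE_Z(V)+\|V\|_1)$. Since $\int(h\circ\Phi)V=\int h\bar V$, it remains to apply the first claim to $\bar V$, with $r\rho$ in place of $\rho$. \eop

\section{Proof of Main Theorems}

We first isolate what is used of the equation. Let $\mu\ge1$ and $h\ge0$. Let $u$ be bounded below by a positive constant, with $u,Xu,\sqrt h\,u\in L^2_{\rm loc}$, and put $w=\log u$. We write $u\in\cS^\pm(\mu,h)$ if there is $P$ with $uP\in L^2_{\rm loc}$ such that, with $D=|P|^2+|Xw|^2$,
\begin{equation}\label{class}
P\cdot Xw\ge\frac D\mu-\mu h,\qquad\pm\big(X_0u+X^*(uP)\big)\ge-u\big(\sqrt{hD}+\mu h\big).
\end{equation}

\begin{lemma}\label{member}
Let $k>0$ and
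$$\mu=4(\Lambda+1/\lambda),\qquad h=(|b|+|g|/k)^2+|c|^2+|d|+|f|/k .$$
If $u\ge0$ is a weak supersolution of \eqref{eq}, then $u+k\in\cS^+(\mu,h)$. If it is a solution, then also $u+k\in\cS^-(\mu,h)$. For a weak solution of any sign, $\sqrt{u^2+k^2}\in\cS^-(\mu,h)$.
\end{lemma}
\pf Write the new function as $\bar u=\beta(u)$, and let $w=\log\bar u$. Put $b'=(bu+g)/\bar u$ and $P=AXw+\beta'(u)b'$. Then $|b'|\le|b|+|g|/k$, $|\beta'|\le1$ and $0\le\beta''\le1/\bar u$. By $(H_1)$,
$$P\cdot Xw\ge\frac4\mu\big(|AXw|^2+|Xw|^2\big)-|b'||Xw|\ge\frac{2D}\mu-\frac4\mu|b'|^2-\frac D\mu-\frac\mu4|b'|^2 .$$
As $\mu\ge8$, the first inequality in \eqref{class} follows. For a solution, Lemma \ref{chain}, applied to $\beta(u)+u$ with both signs, gives
$$X_0\bar u+X^*(\bar uP)=\beta'(u)(c\cdot Xu+du+f)-\beta''(u)(AXu+bu+g)\cdot Xu .$$
For a supersolution and $\beta(u)=u+k$ this holds with $\ge$. The first term on the right has modulus at most $\bar u(|c|\sqrt D+|d|+|f|/k)$. The second vanishes if $\beta(u)=u+k$, and is at most $\bar u|b'|^2/(4\lambda)$ in the other case. \eop

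From here through Corollary \ref{unit} we assume $[h]_\Omega\le h_0$ and write $\cS^\pm=\cS^\pm(\mu,h)$. {\it All constants there are stable. They may depend on $\gamma$ and $h_0$, but not on $\mu$.} The number $\gamma\in[0,2)$ enters only through \eqref{form}, and need not be related to $Q$. All balls are Euclidean and lie in a fixed compact subset of $\Omega$.

Let $\beta$ be smooth on $\R$ with $\beta'\ne0$, and put $\tau=1-\beta''/\beta'$. Suppose that $u\in\cS^\pm$ and that, with the same sign,
\begin{equation}\label{tau}
1/B\le\pm\tau\le B
\end{equation}
for some $B\ge1$. The function $\tilde\beta(t)=\beta(\log t)$ satisfies $\tilde\beta''=-\tau\tilde\beta'/t$. Assume that $\tilde\beta''$ is bounded on $[\inf u,\infty)$. For the sign $+$ this is automatic, because $|\tilde\beta'|$ then decreases. Lemma \ref{chain}, applied to $\tilde\beta$ or $-\tilde\beta$, shows that for a suitable sign $\sigma$
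\begin{equation}\label{basic}
\sigma\big(X_0\beta+X^*(\beta'P)\big)\ge|\beta'|\big(|\tau|P\cdot Xw-\sqrt{hD}-\mu h\big)\ge|\beta'|\Big(\frac D{2B\mu}-3B\mu h\Big).
\end{equation}
Here $\beta$, $\beta'$ and $\tau$ are evaluated at $w$, and $\sigma=1$ if $u\in\cS^+$ and $\beta'>0$.

\begin{lemma}\label{gain}
Let $1<\kappa<Q/(Q-2)$, and let $U'\subset U$ be concentric balls whose radii differ by $\delta\le1$. Let $u\in\cS^\pm$, and let $\beta>0$ satisfy \eqref{tau} and $\mu|\beta'|\le B\beta$. For the sign $-$, assume that $\beta(w)=e^{pw}$ with $p>1$. Then
$$\|\beta(w)\|_{L^\kappa(U')}\le C(B/\delta)^C\|\beta(w)\|_{L^1(U)} .$$
\end{lemma}
\pf Suppose first that $\tilde\beta''$ is bounded; the special form of $\beta$ is not needed then. We have $\beta(w)\le\text{const}\cdot u^2$, so $h\beta(w)\in L^1_{\rm loc}$. Take a cut-off function $\eta$ between $U'$ and $U$, and put $V=\eta^2\beta$, $G=\eta^2\beta'P$. By \eqref{basic} and Young's inequality,
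$$\sigma(X_0V+X^*G)\ge\frac{\eta^2|\beta'|D}{4B\mu}-CB^2\big(\delta^{-2}\beta\,1_U+hV\big).$$
The left side has compact support and is bounded below by an integrable function. It is therefore a finite measure, and its integral is $-\sigma\int V\dv X_0$. It follows that
$$\|X_0V+X^*G\|+\frac1{B\mu}\int\eta^2|\beta'|D\le CB^2\Big(\delta^{-2}\int_U\beta+\int hV\Big).$$
Since $(|XV|^2+|G|^2)/V\le2B\eta^2|\beta'|D/\mu+8\beta|X\eta|^2$, we get
$$\cE(V)\le CB^4\Big(\delta^{-2}\int_U\beta+\int hV\Big)<\infty .$$
We use \eqref{form} with $\rho^{2-\gamma}$ a small multiple of $B^{-4}$, and absorb $\cE(V)$. This gives $\cE(V)\le C(B/\delta)^C\int_U\beta$, and \eqref{sobolev} gives the claim.

There remains the case $\beta=e^{pw}$ with $p>2$. Let $\beta_L=\beta$ for $w\le L$, and let $\beta_L''/\beta_L'$ decrease smoothly from $p$ to $2$ on $[L,L+1]$ and equal $2$ afterwards. Then $\beta_L\le\beta$ and $\beta_L'\le p\beta_L$. Also \eqref{tau} holds for $\beta_L$ with the same $B$, and $\tilde\beta_L''$ is bounded. We apply the first part to $\beta_L$ and let $L\to\infty$. \eop

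\begin{cor}\label{moser}
Let $U'\Subset U$ be concentric balls, $0<\eps\le1$ and $1<p<Q/(Q-2)$. If $u\in\cS^+$, then
\begin{equation}\label{m1}
\sup_{U'}u^{-\eps/\mu}\le C\int_Uu^{-\eps/\mu},\qquad\|u\|_{L^p(U')}^{\eps/\mu}\le C\int_Uu^{\eps/\mu}.
\end{equation}
If $u\in\cS^-$, then for every $p>1$
\begin{equation}\label{m2}
\sup_{U'}u\le C\mu^C\|u\|_{L^p(U)} .
\end{equation}
\end{cor}
\pf We apply Lemma \ref{gain} to $\beta=e^{p_jw}$, $p_j=p_0\kappa^j$, on balls $U_j$ shrinking geometrically from $U$ to $U'$. Here $\tau=1-p_j$. As long as $B=B_0\kappa^j$ is allowed, we get
$$\|u^{p_0}\|_{L^{\kappa^{j+1}}(U_{j+1})}\le\big(C^{j+1}B_0^C\big)^{\kappa^{-j}}\|u^{p_0}\|_{L^{\kappa^j}(U_j)},$$
and the product of these factors is at most $CB_0^C$. For the first inequality take $p_0=-\eps/\mu$ and $B_0=2$. For \eqref{m2} take $p_0=p$ and $B_0=C\mu$. For the second inequality in \eqref{m1}, choose $\kappa>p$ and the integer $J\ge1$ such that $p_0=p\kappa^{-J}$ lies in $(\eps/(\kappa\mu),\eps/\mu]$. For $j<J$ we have $p_j\le p/\kappa<1$, so $B_0=C$ is allowed. Thus $\|u\|^{p_0}_{L^p(U')}\le C\int_Uu^{p_0}$, and we finish by H\"older's inequality. \eop

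We come to the Poincar\'e type inequality. The idea of following paths after a mollification, and paying for the mollification with fractional regularity, is taken from Guerand and Mouhot \cite{GM}.

\begin{lemma}\label{poin}
Let $x_0\prec y_0$. There are balls $U_-$, $U_+$ centred at $x_0$, $y_0$, and an open set $U\Subset\Omega$ containing them, with the following property. If $|v|\le1$ and $X_0v+X^*G\ge-H$ in $U$, then
$$\int_{U_-}\int_{U_+}\big(v(x)-v(y)\big)_+\,dy\,dx\le C\Big(\int_U|Xv|+|G|+|H|\Big)^{1/(s+2)} .$$
The sets and the constant can be kept under small perturbations of the vector fields.
\end{lemma}
\pf Take a path as in the definition of $x_0\prec y_0$. Freeze all but $n$ of its times, so that the rank is still $n$. Let the remaining times $t$ vary in a small ball $\Delta$ on which they are positive, and let $\Psi_t(x)$ be the end point of the path started at $x$. By the inverse function theorem there are balls $U_\pm$ such that $U_+\subset\{\Psi_t(x):t\in\Delta\}$ for all $x\in U_-$. We may arrange that all these paths lie in a set $U''\Subset U'\Subset U\Subset\Omega$, and that both properties persist under small perturbations.

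Let $\eps$ be any number larger than the integral on the right. We may assume that it is small. Take $\eta\in C_0^\infty(U)$ with $\eta\ge0$ and $\eta=1$ on $U'$. Then $X_0(\eta v)+X^*(\eta G)\ge-C(1+|G|+|H|)1_U$. As in Lemma \ref{gain}, the left side is a measure of total variation at most $C$. By \eqref{trans},
$$\|v(\cdot+y)-v\|_{L^1(U'')}\le C\delta^{1/(s+1)}\qquad\text{for }|y|\le\delta:=\eps^{(s+1)/(s+2)}.$$
Also $\|(X^*G)_\delta\|_{L^1(U'')}\le C\eps/\delta$. Put $\Gamma=(X_0v_\delta)_-+|Xv_\delta|$. With \eqref{fr} we obtain
$$\int_{U''}\big(|v-v_\delta|+\Gamma\big)\le C\big(\delta^{1/(s+1)}+\eps/\delta\big)\le C\eps^{1/(s+2)} .$$
The difference $v_\delta(x)-v_\delta(\Psi_t(x))$ is at most the integral of $\Gamma$ along the path. The flows have Jacobians bounded above and below. So, by the area formula,
$$\int_{U_-}\int_{U_+}\big(v_\delta(x)-v_\delta(y)\big)_+dy\,dx\le C\int_\Delta\int_{U_-}\big(v_\delta(x)-v_\delta(\Psi_t(x))\big)_+dx\,dt\le C\int_{U''}\Gamma .$$
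The last two displays prove the lemma. \eop

The next lemma links positive and negative powers of $u$. Its second step follows Trudinger's method \cite{Tr} of estimating the moments of the logarithm.

\begin{lemma}\label{cross}
With $U_\pm$ as in Lemma \ref{poin}, there is a constant $\eps\in(0,1]$ such that for all $u\in\cS^+$
$$\int_{\frac12U_-}u^{\eps/\mu}\;\int_{\frac12U_+}u^{-\eps/\mu}\le C .$$
\end{lemma}
\pf {\it Step 1.} Put $W=w/(4\mu)$. For $a\in\R$ and $L\ge1$ let
$$v=\beta(w)=\tanh\frac{W-a}L,\qquad G=\beta'(w)P .$$
Then $0<\beta'\le1/(4\mu L)$ and $\frac12\le\tau\le\frac32$. By \eqref{basic} with $B=2$,
$$X_0v+X^*G\ge\frac{\beta'D}{4\mu}-\frac{2h}L .$$
We test this with $\eta^2$, where $\eta\in C_0^\infty(\Omega)$ equals $1$ on $U$. We have $\int\eta^2h\le C$ by \eqref{form}, and $2|\eta G\cdot X\eta|\le\eta^2\beta'D/(8\mu)+2|X\eta|^2$. Hence $\int_U\beta'D\le C\mu$, and
$$\int_U|Xv|^2+|G|^2=\int_U\beta'^2D\le C/L .$$
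Let $m_-(a)=|U_-\cap\{W>a\}|$, $m_+(a)=|U_+\cap\{W<a\}|$ and $\theta=1/(4s+8)$. Lemma \ref{poin} gives
$$m_-(a+L)\,m_+(a-L)\le CL^{-2\theta}\qquad(a\in\R,\ L\ge1).$$
The function $m_--m_+$ is nonincreasing, positive near $-\infty$ and negative near $+\infty$. After multiplying $u$ by a constant, we may assume that it is $\ge0$ for $a<0$ and $\le0$ for $a>0$. Then $m_-(3L)^2\le m_-(3L)m_+(L)$ and $m_+(-3L)^2\le m_-(-L)m_+(-3L)$. Thus
\begin{equation}\label{tail}
m_-(3L)+m_+(-3L)\le CL^{-\theta}.
\end{equation}

{\it Step 2.} On $U_-$ put $l=\log(1+e^W)$. On $U_+$ put $l=\log(1+e^{-W})$. We treat each ball separately, in the same way. For $k>0$ let $\beta(w)=(k+1+l)^k$. Since $|l_{WW}|\le|l_W|\le1$, we have $|\beta_W|\le\beta$ and $|\beta_{WW}|\le2|\beta_W|$. So Lemma \ref{gain} applies with $B=2$, for every $k$.

Let $k_j=\kappa^j\theta/2$, let the balls $U_j$ shrink geometrically from $U_\pm$ to $\frac12U_\pm$, and let $N_j=\|k_j+1+l\|_{L^{k_j}(U_j)}$. By \eqref{tail}, $N_0\le C$. Lemma \ref{gain} and the triangle inequality give
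$$N_{j+1}\le C^{(j+1)/k_j}N_j+Ck_j ;$$
for the finitely many $j$ with $k_{j+1}<1$ we use the quasi-triangle inequality. The product of the factors $C^{(j+1)/k_j}$ converges, so $N_j\le Ck_j$. Hence $\|l\|_{L^k(\frac12U_\pm)}\le Ck$ for all integers $k\ge1$. Summing the exponential series, we get $\int_{\frac12U_\pm}e^{4\eps l}\le C$ for small $\eps$. As $l\ge\mp W$ on $U_\pm$, the lemma follows. \eop

\begin{cor}\label{unit}
Let $x_0\prec y_0$ and $1<p<Q/(Q-2)$. There are balls $U_-$, $U_+$ centred at $x_0$, $y_0$ such that
$$\|u\|_{L^p(U_-)}\le e^{C\mu}\inf_{U_+}u\quad\text{for }u\in\cS^+,\qquad\sup_{U_-}u\le e^{C\mu}\inf_{U_+}u\quad\text{for }u\in\cS^+\cap\cS^- .$$
The balls and $C$ can be kept under small perturbations of the vector fields.
\end{cor}
\pf Lemma \ref{cross} and \eqref{m1} give $\|u\|_{L^p(\frac14U_-)}\le C^{\mu/\eps}\inf_{\frac14U_+}u$. For the second claim use \eqref{m2} as well, and rename $\frac18U_\pm$ as $U_\pm$. \eop

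We now pass to small scales.

\begin{lemma}\label{inv}
There are a ball $U_-\subset\B$ and constants $\vartheta\in(0,\frac12)$ and $C$, depending only on $m,s,\gamma$, with the following property. For each compact $\cK\subset\Omega$ there is $\eps_0>0$ such that, if $x\in\cK$, $r+r^{2-\gamma}\|h\|_{q/2}\le\eps_0$ and $u\in\cS^+(\mu,h)$ in $\cB_r(x)$, then
$$\frac1{|U_-|}\int_{U_-}u\circ\Phi_{x,r}\le e^{C\mu}\inf_{\cB_{\vartheta r}(x)}u .$$
If also $u\in\cS^-(\mu,h)$, the left side can be replaced by the supremum of $u$ on $\Phi_{x,r}(U_-)$.
\end{lemma}
\pf The system $Y_0,\dots,Y_m$ satisfies $(H_2)$ on $\B$, with $\sum\omega_k$ in place of $Q$. By Lemma \ref{path} there is $\xi_0\prec0$ for this system. We apply Corollary \ref{unit} to it, with $h_0=1$, the given $\gamma$ and a fixed $p$. This determines $U_\pm$ and $C$. We choose $\vartheta$ so that $\delta_\vartheta\B\subset U_+$. By Lemma \ref{lift}, the same $U_\pm$ and $C$ serve for $Z_0,\dots,Z_m$ when $r$ is small.

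Put $\tilde u=u\circ\Phi$ and $\tilde P=rP\circ\Phi$. Pull-back by a submersion preserves local integrability and inequalities between distributions. We have $Z\tilde u=r(Xu)\circ\Phi$ and
$$Z_0\tilde u+Z^*(\tilde u\tilde P)=r^2\big(X_0u+X^*(uP)\big)\circ\Phi+\tilde u\sum_{i=1}^m\big(r(\dv X_i)\circ\Phi-\dv Z_i\big)\tilde P_i .$$
The last sum is $O(r)|\tilde P|$. So $u\in\cS^\pm(\mu,h)$ implies $\tilde u\in\cS^\pm(\mu,\tilde h)$ for the fields $Z_j$, where $\tilde h=2r^2h\circ\Phi+C'r^2$. By Corollary \ref{trace}, $[\tilde h]_\B\le1$ if $\eps_0$ is small. Since $\Phi_{x,r}(\delta_\vartheta\B)=\cB_{\vartheta r}(x)$, Corollary \ref{unit} gives the result. \eop

\noindent{\bf Proof of Theorem \ref{T1}.} Divide the equation by $\sqrt{\lambda\Lambda}$. This multiplies $X_0$ and the lower order coefficients by a constant, and changes neither $s$ nor $Q$. So we may assume $\lambda\Lambda=1$, and then $\mu=8\sqrt{\Lambda/\lambda}$ in Lemma \ref{member}. Let $\cK$ be a compact neighbourhood of $\overline{\Omega'}$ in $\Omega''$. We apply \eqref{m2} with $p=2$ to $\sqrt{u^2+k^2}$, and let $k\downarrow k_0$. This bounds $|u|$ near $\cK$ by $C'(\|u\|_{L^2(\Omega'')}+k_0)$. By linearity we may thus assume that $|u|\le1$ near $\cK$ and $k_0\le1$.

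Let $x\in\cK$, and let $u_*$ and $u^*$ be the infimum and supremum of $u$ on $\cB_r(x)$. The functions $u-u_*$ and $u^*-u$ are nonnegative solutions there, with $g,f$ replaced by $\pm(g+ab)$, $\pm(f+ad)$ for some $|a|\le1$. We use Lemma \ref{member} with $k=r^{(2-\gamma)/4}$. Then $r^{2-\gamma}\|h\|_{q/2}\le C'k^2$, so Lemma \ref{inv} applies to $u-u_*+k$ and $u^*-u+k$ for all small $r$. Adding the two inequalities, we get
$$\osc_{\cB_{\vartheta r}(x)}u\le\big(1-e^{-C\mu}\big)\osc_{\cB_r(x)}u+2r^{(2-\gamma)/4}.$$
By iteration, $\osc_{\cB_r(x)}u\le C'r^{\alpha_0}$ with $\alpha_0=e^{-C\mu}$, for a larger $C=C(m,s,\gamma)$. Finally, $\delta_r\B\supset r^s\B$ and $\xi\mapsto e^{\pi\xi}x$ is a submersion at $0$. So $\cB_r(x)$ contains the Euclidean ball of radius $r^s/C'$ about $x$. The theorem follows with $\alpha=\alpha_0/s$, which has the required form after enlarging $C$. \eop

\noindent{\bf Proof of Theorem \ref{T2}.} We may assume $p>1$. By Lemma \ref{path}, each $x\in\cK$ satisfies $x\prec y$, and it does so within some $\Omega_x\Subset\Omega$. Let $k>k_0$. For the function $h$ of Lemma \ref{member}, Corollary \ref{trace} bounds $[h]_{\Omega_x}$ in terms of the norms of $b,c,d$. We apply Corollary \ref{unit} to $u+k$ in $\Omega_x$. Then we cover $\cK$ by finitely many of the balls $U_-$, let $U$ be the intersection of the corresponding $U_+$, and let $k\downarrow k_0$. \eop

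\section{Proof of the Sharpness Results}

For $t\le-1$ we introduce in \eqref{kol} the self-similar variables
$$\tau=\log|t|,\qquad y=|t|^{-3/2}x,\qquad z=|t|^{-1/2}v-y .$$
If $a=\mathsf a(y,z)$, the equation becomes $\ptl_\tau u+\cG u=0$, where
$$\cG=\Big(z-\frac y2\Big)\ptl_y-\frac32z\,\ptl_z+\ptl_z(\mathsf a\,\ptl_z).$$
Let $a_0(z)$ be smooth and nondecreasing, with $a_0=1/K$ for $z\le-2$, $a_0=K$ for $z\ge-2+1/K$, and $a_0'\le CK^2$. Let $\chi\ge0$ be smooth, with $\chi(y)+\chi(-y)=1$ and $\chi(y)=1$ for $y\ge1$. We take
$$\mathsf a(y,z)=\chi(y)a_0(z)+\chi(-y)a_0(-z).$$
Let $(y_\tau,z_\tau)$ be the diffusion process generated by $\cG$. Its law is symmetric under $(y,z)\mapsto(-y,-z)$. The next lemma shows that it has a trap, and hence two, in which it stays for an exponentially long time. Until the end of the proof of (a), constants are absolute.

\begin{lemma}\label{trap}
There is $\eps>0$ such that for large $K$ and $T=e^{\eps K}$,
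\begin{equation}\label{exit}
\mathbb P(y_T+z_T\le1)\le e^{-\eps K/2}\qquad\text{if }y_0\ge6,\ z_0\ge-2 .
\end{equation}
For every starting point,
\begin{equation}\label{mom}
\mathbb E(y_T^2+z_T^2)\le y_0^2+z_0^2+CK^4 .
\end{equation}
\end{lemma}
\pf The bound \eqref{mom} follows from
$$\cG(y^2+z^2)=2yz-y^2-3z^2+2\mathsf a+2z\,\ptl_z\mathsf a\le-\tfrac12(y^2+z^2)+CK^4 .$$

For \eqref{exit} we build a barrier. Let $j(z)$ be the continuous function which equals $\frac12$ for $z\le-2$, has slope $6\eps K$ on $[-2,10]$, then has slope $-6\eps K$ until it vanishes at a point $z_1\le23$, and is $0$ afterwards. Put $\varphi(z)=\exp\int_z^\infty j/a_0$. Then $\varphi\ge1$ everywhere, $\varphi\le C$ for $z\ge-2$, and $\varphi(-3)\ge e^{K/2}$. For $y\ge1$,
$$\cG\varphi=\Theta\varphi,\qquad\Theta=-j'+\frac j{a_0}\Big(j+\frac32z\Big).$$
For $z<-2$ we have $\Theta=K(\frac14+\frac34z)\le\frac58Kz$. On $(-2,-2+1/K)$ we have $j\le1$, so the second term of $\Theta$ is negative. On $(-2+1/K,z_1)$ that term is at most $C(\eps^2K+1)$, which is at most $\eps K$ if $\eps$ is small and $K$ is large. Hence $\Theta\le-5\eps K$ on $(-2,10)$, and $\Theta\le7\eps K$ for $z>10$. In all cases
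$$\Theta\le\eps K(z-3),\qquad\Theta\varphi\le CK .$$

Now let
$$\Psi=\varphi(z)\,e^{-\eps K(\min(y,6)-4)}\qquad\text{on }\mathcal D=\{y>4,\ z>-3\}.$$
For $y<6$ we have $\cG\Psi=(\Theta-\eps K(z-y/2))\Psi\le0$. For $y>6$ we have $\cG\Psi=\Theta\Psi\le CKe^{-2\eps K}$. Moreover $\Psi\ge1$ on $\ptl\mathcal D$, and $\Psi(y_0,z_0)\le Ce^{-2\eps K}$. It\^o's formula applies to $\Psi$. Indeed, $\varphi$ is $C^1$ and piecewise $C^2$, and $\min(y_\tau,6)$ is absolutely continuous in $\tau$, with zero derivative almost everywhere on $\{y_\tau\ge6\}$. So the probability of leaving $\mathcal D$ by time $T$ is at most $C(1+KT)e^{-2\eps K}\le e^{-\eps K/2}$. In $\mathcal D$ we have $y+z>1$. \eop

\noindent{\bf Proof of Theorem \ref{T3}(a).} We construct a block which reproduces the profile $\mathsf v(x,v)=v$ at a scale smaller by a factor less than $e^{-T/2}$, while the amplitude loses only a power of $K$. Then we repeat the block.

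{\it Step 1: the block.} On $-e^T\le t\le-\frac12$ let $a=\mathsf a(y,z)$ for $t\le-1$, and $a=1$ for $t>-1$. We solve \eqref{kol} with the data $u(-e^T,x,v)=\phi(e^{-3T/2}x,e^{-T/2}v)$, and put $R\phi=u(-\frac12,\cdot)$. Precisely,
$$R\phi(x,v)=\mathbb E\,\phi(y_T,y_T+z_T),$$
where $(y_0,y_0+z_0)$ is Gaussian with mean $(x+v/2,v)$ and a fixed nondegenerate covariance. Let $\|\phi\|_*=\sup|\phi|/(1+x^2+v^2)$. By \eqref{mom}, and by differentiating the Gaussian density,
\begin{equation}\label{R}
|R\phi|+|\nabla R\phi|+|\nabla^2R\phi|\le CK^4\|\phi\|_*(1+x^2+v^2).
\end{equation}

For $(x,v)=(0,K)$ the mean of $(y_0,z_0)$ is $(K/2,K/2)$. By \eqref{exit}, $y_T+z_T>1$ outside an event of probability at most $2e^{-\eps K/2}$. With \eqref{mom} and the Cauchy--Schwarz inequality this gives $R\mathsf v(0,K)\ge\frac12$. By symmetry $R\mathsf v(0,0)=0$. So there is $v_*\in[0,K]$ such that the functional $l(\phi)=\ptl_vR\phi(0,v_*)$ satisfies
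$$l(\mathsf v)\ge\frac1{2K},\qquad|l(\phi)|\le CK^6\|\phi\|_* .$$

Let $\sigma=K^{-16}$ and $S\phi(x,v)=R\phi(\sigma^3x,v_*+\sigma v)-R\phi(0,v_*)$. We have
$$\|S\phi-\sigma l(\phi)\mathsf v\|_*\le CK^6\sigma^2\|\phi\|_* .$$
Where $|(\sigma^3x,\sigma v)|\le1$ this follows from Taylor's formula and \eqref{R}; elsewhere \eqref{R} bounds each term separately. If $\|\phi-\mathsf v\|_*\le K^{-8}$, then $l(\phi)\ge1/(4K)$. Hence, for large $K$,
\begin{equation}\label{cone}
\|\phi-\mathsf v\|_*\le K^{-8}\quad\Longrightarrow\quad S\phi=A\hat\phi,\quad\text{with }A\ge K^{-18},\ \ \|\hat\phi-\mathsf v\|_*\le K^{-8}.
\end{equation}

{\it Step 2: repetition.} The form of \eqref{kol} and the bounds on $a$ are preserved by the maps
$$(t,x,v)\mapsto(\bar t+r^2t,\ \bar x+r^3x-r^2t\bar v,\ \bar v+rv).$$
Start with $t_0=x_0=v_0=0$, $r_0=A_0=1$, and $u(0,\cdot)=\phi_0\in C_0^\infty(\R^2)$ with $\|\phi_0-\mathsf v\|_*\le K^{-8}$. Suppose that $a$ and $u$ are defined up to time $t_i$, and that
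\begin{equation}\label{ind}
u(t_i,x_i+r_i^3x,v_i+r_iv)=\text{const}+A_i\phi_i(x,v),\qquad\|\phi_i-\mathsf v\|_*\le K^{-8}.
\end{equation}
We append the image of the block under the map with $r=r_ie^{-T/2}$ that sends $(-e^T,0,0)$ to $(t_i,x_i,v_i)$. Let $(t_{i+1},x_{i+1},v_{i+1})$ be the image of $(-\frac12,0,v_*)$. By \eqref{cone}, \eqref{ind} holds for $i+1$, with
$$r_{i+1}=\sigma e^{-T/2}r_i,\qquad A_{i+1}\ge K^{-18}A_i .$$
We have $0<t_{i+1}-t_i\le r_i^2$, $|v_{i+1}-v_i|\le Kr_i$ and $|x_{i+1}-x_i|\le|v_i|r_i^2$. So the points $(t_i,x_i,v_i)$ converge, to a point with time $t_\infty>0$. We put $a=1$ for $t\ge t_\infty$.

To continue $u$ past $t_\infty$, let $u_i$ be the bounded solution which has the coefficient $a$ up to time $t_i$ and the coefficient $1$ afterwards. It is smooth in $(x,v)$, and $|u_i|\le\sup|\phi_0|$. Testing with $\eta^2u_i$ bounds $\ptl_vu_i$ in $L^2_{\rm loc}$, uniformly in $i$. The coefficients converge to $a$ almost everywhere. So a weak limit of the $u_i$ is a bounded weak solution of \eqref{kol} on $(0,\infty)\times\R^2$, and it equals the continuous function $u$ for $t<t_\infty$.

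By \eqref{ind},
$$u(t_i,x_i,v_i+r_i)-u(t_i,x_i,v_i)\ge\tfrac12K^{-18i},\qquad r_i\le e^{-iT/2}.$$
If the solution is $C^\alpha$ near the limit point, then $\alpha\le36\,e^{-\eps K}\log K<e^{-\eps K/2}$. This proves (a) with $c_0=\eps/2$. \eop

\noindent{\bf Proof of Theorem \ref{T3}(b).} Let $\mathfrak L$ be the Lie algebra generated by $X_0,\dots,X_m$. Choose $T_1,\dots,T_k\in\mathfrak L$, $k<n$, whose values at $x_0$ form a basis of $\mathfrak L(x_0)$. Put $F_z=e^{z_1T_1}\cdots e^{z_kT_k}$. For $T\in\mathfrak L$, the vectors
$$(dF_z)^{-1}T(F_zx_0)\qquad\text{and}\qquad(dF_z)^{-1}\ptl_{z_i}F_zx_0$$
have all their Taylor coefficients at $z=0$ in $\mathfrak L(x_0)$, since these are values of commutators. At $z=0$ the vectors of the second kind span $\mathfrak L(x_0)$. So each $X_j$ is tangent to the submanifold $\{F_zx_0\}$ to infinite order at $x_0$.

Take coordinates $(z,y)\in\R^k\times\R^{n-k}$ centred at $x_0$ in which this submanifold is $\{y=0\}$. Then for every $N$
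$$|X_jy|+|X_iX_jy|\le C|y|+C_N|z|^{N+1}.$$
Let $\chi$ be smooth and supported in the unit ball, with $0\le\chi\le\chi(0)=1$. Put $u_N=r_N^2\,\chi(z/r_N,y/r_N^N)$. If $r_N\le2^{-N}$ is small enough, then $X_j(y/r_N^N)$ and $X_iX_j(y/r_N^N)$ are bounded on the support of $u_N$, independently of $N$. Hence so are $u_N$, $X_ju_N$ and $X_iX_ju_N$. For $u=\sum_{N\ge1}2^{-N}u_N$, the functions $u$, $Xu$ and $f=X_0u+X^*Xu$ are therefore bounded, and $u$ is continuous. But for $|y|=r_N^N$
$$u(0,0)-u(0,y)\ge2^{-N}r_N^2\ge|y|^{3/N},$$
so $u$ is not H\"older continuous at $x_0$ with any exponent. \eop

\end{document}
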